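\documentclass[reqno,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}

\begin{document}

\title{Stable $s$-minimal cones in $\mathbb{R}^3$ are flat for all $s\in(0,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of a theorem of Cabr\'e, Cinti, and Serra: for $s$ close to $1$, a stable $s$-minimal cone in $\R^3$ which is $C^2$ away from its vertex is a half space. The same proof covers every $s\in(0,1)$. It consists of testing stability with one minus a translation Jacobi field, and integrating by parts once along the trace of the cone on the sphere. The only results that we quote are the formulas for the first and second variations of the fractional perimeter.
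\end{abstract}

\maketitle

\section{Introduction}

In this paper we give an elementary proof of the flatness of stable $s$-minimal cones in $\R^3$ (see Theorem \ref{main}). The result is due to Cabr\'e, Cinti, and Serra \cite{CCS} when $s$ is close to $1$. Our argument needs no restriction on $s\in(0,1)$.

Under the stronger hypothesis that the cone is a minimizer, flatness had been obtained by Savin and Valdinoci \cite{SV} in the plane, and by Caffarelli and Valdinoci \cite{CV} up to dimension $7$ when $s$ is close to $1$. For stable cones and $s$ close to $1$, the theorem of \cite{CCS} was extended to $\R^4$ by Chan, Dipierro, Serra, and Valdinoci \cite{CDSV}, and to dimensions $3\le n\le 7$ by Dipierro, Serra, Tsiamis, and Valdinoci \cite{DSTV}. Both works rest on curvature and sheet separation estimates. Tsiamis \cite{T} treated $\R^3$ for $s$ close to $0$, through a compactness theory as $s\downarrow0$. For the remaining values of $s$, the Lawson cones in $\R^3$ are known to be unstable \cite{GQWZ}, but we are not aware of an earlier classification of general cones.

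To state the theorem, recall that the $s$-perimeter of Caffarelli, Roquejoffre, and Savin \cite{CRS} is given, for $E\subset\R^3$ and a bounded open set $\Omega$, by
\[
P_s(E,\Omega):=\iint_{(E\times E^c)\setminus(\Omega^c\times\Omega^c)}K(x-y)\,dx\,dy,
\qquad K(z):=|z|^{-3-s}.
\]
A cone is an open set $\Sigma$ invariant under all dilations about $0$. It has \emph{nonempty boundary of class $C^2$ away from $0$} if $M:=\partial\Sigma\setminus\{0\}$ is a nonempty embedded $C^2$ surface with $\Sigma$ locally on one side. In that case we write $\nu$ for the outer unit normal. The trace $\gamma:=M\cap S^2$ consists of finitely many disjoint closed $C^2$ curves, whose total length we call $L$. Stability is understood as in \cite{CCS}.

\begin{defi}\label{defstable}
Such a cone $\Sigma$ is \emph{stable} if, for the flow $\Phi^t_X$ of every vector field $X\in C^\infty_c(B_1\setminus\{0\};\R^3)$,
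\[
\liminf_{t\to0}\frac{P_s(\Phi_X^t(\Sigma),B_1)-P_s(\Sigma,B_1)}{t^2}\ge0 .
\]
\end{defi}

The next statement is Theorem 1.2 of \cite{CCS}, with the range $(s_*,1)$ replaced by $(0,1)$.

\begin{thm}\label{main}
Let $s\in(0,1)$. Every stable cone $\Sigma\subset\R^3$ with nonempty boundary of class $C^2$ away from $0$ is a half space.
\end{thm}

Let us describe the proof. In \cite{CCS}, stability is tested with a radial function. Together with the $BV$ estimate of \cite{CSV}, this gives an integral curvature bound on $\gamma$. From that bound one still has to control the length of each component of $\gamma$ (by a topological lemma and an iteration), show that there is only one component and that it is close to a great circle, and apply the regularity theory for Lipschitz $s$-minimal graphs \cite{FV}.

All these steps can be avoided by multiplying the radial function by
\[
\phi:=1-v\cdot\nu,\qquad\text{where } v:=\frac1L\int_\gamma\nu .
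\]
The argument then has three parts.
\begin{itemize}
\item[a)] Since $v\cdot\nu$ is a Jacobi field, stability bounds the squared nonlocal second fundamental form, weighted by $\phi$, by a Hardy term weighted by $\phi^2$ (Proposition \ref{key}).
\item[b)] An integration by parts along $\gamma$ bounds the Hardy term by $L$ and the oscillation of $\nu$ (Lemma \ref{curve}). This step uses neither stability nor stationarity.
\item[c)] By the choice of $v$, we have $L\phi(x)=\frac12\int_\gamma|\nu(x)-\nu(y)|^2dy$. Thus the extra factor $\phi$ turns the unknown length $L$ into a curvature term. The left side in a) then absorbs the whole right side, and $\nu$ must be constant.
\end{itemize}

Several of the tools are borrowed. The radial function, which nearly saturates a fractional Hardy inequality, is the one used by D\'avila, del Pino, and Wei \cite{DDPW} and in \cite{CCS}. Testing stability with a function of the normal is a classical device, as in Schoen and Simon \cite{SS}, and the algebra in Lemma \ref{tilt} is the ground state substitution (see \cite{FS}). Besides \cite{CCS}, the closest earlier work is \cite{T}. It contains the kernels $k$ and $g$ used below, the equation for the translation Jacobi fields on the trace, and a pinching theorem for stable cones whose normal is almost constant. What we add is the combination of a), b), and c), which requires no smallness assumption.

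Section 2 collects the known facts that we need. Parts a), b), and c) are carried out in Sections 3, 4, and 5, respectively.

\section{Known facts on the first and second variations}

From now on $\Sigma$ is as in Theorem \ref{main}. Integrals on $M$ and on $\gamma$ are taken with respect to area and length. For $x,y\in M$ we set
\[
D(x,y):=1-\nu(x)\cdot\nu(y)=\tfrac12|\nu(x)-\nu(y)|^2,\qquad
c^2(x):=2\int_M D(x,y)K(x-y)\,dy .
\]
The function $c^2$ is the squared nonlocal second fundamental form. For a bounded $f\in C^1(M)$ and for $\zeta\in C^1_c(M)$, let
\[
Q(f,\zeta):=\iint_{M\times M}\big(f(x)-f(y)\big)\big(\zeta(x)-\zeta(y)\big)K(x-y)\,dx\,dy-\int_M c^2f\zeta .
\]
These integrals converge absolutely. Indeed, $M$ has quadratic area growth, and the increments of $f$, $\zeta$, and $\nu$ are $O(\min\{1,|x-y|\})$ when one of the two points stays in a compact subset of $M$.

The variation formulas of \cite[Theorem 6.1]{FFMMM} and \cite{DDPW} express stability in the following standard way, which is also the starting point of \cite{CCS}.

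\begin{thm}[\cite{FFMMM,DDPW}]\label{variation}
For every $x\in M$ and every $\zeta\in C^1_c(M)$,
\[
H(x):=\mathrm{p.v.}\int_{\R^3}(\chi_{\Sigma^c}-\chi_\Sigma)(y)\,K(x-y)\,dy=0
\qquad\text{and}\qquad Q(\zeta,\zeta)\ge0 .
\]
\end{thm}

The second variation is usually written for $\zeta=X\cdot\nu$ with $X$ smooth. To reach every $\zeta\in C^1_c(M)$, rescale so that its support lies in $B_1$, extend $\zeta\nu$ to a field in $C^1_c(B_1\setminus\{0\};\R^3)$, and mollify.

It is also well known that the components of $\nu$ are Jacobi fields; see, e.g., \cite{CC,T}. We include a proof that uses only the $C^2$ regularity of $M$.

\begin{lem}\label{jacobi}
For all $v\in\R^3$ and $\zeta\in C^1_c(M)$ we have $Q(v\cdot\nu,\zeta)=0$.
\end{lem}

\begin{proof}
Define $H_\varepsilon$ and $Q_\varepsilon$ as $H$ and $Q$, with $K$ replaced everywhere by $K_\varepsilon(z):=(|z|^2+\varepsilon^2)^{-(3+s)/2}\le K(z)$. The function $H_\varepsilon$ is smooth in $\R^3$. The divergence theorem in $\Sigma\cap(B_R\setminus B_{1/R})$ gives, as $R\to\infty$,
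\[
\nabla H_\varepsilon(x)=2\int_M K_\varepsilon(x-y)\,\nu(y)\,dy .
\]
Put $f:=v\cdot\nu$. The field $T:=v-f\nu$ is $C^1$ and tangent to $M$, and
\[
T(x)\cdot\nu(y)=f(y)-f(x)+f(x)D(x,y).
\]
Symmetrizing in $x$ and $y$, and then integrating by parts on $M$, we find
\begin{equation}\label{Qeps}
Q_\varepsilon(f,\zeta)=-\int_M\zeta\,T\cdot\nabla H_\varepsilon=\int_M H_\varepsilon\,\mathrm{div}_M(\zeta T).
\end{equation}

For $x\in M$, let $\Pi_x:=\{y:(y-x)\cdot\nu(x)<0\}$. By symmetry,
\[
H_\varepsilon(x)=2\int_{\R^3}(\chi_{\Pi_x}-\chi_\Sigma)(y)\,K_\varepsilon(x-y)\,dy,
\]
and likewise for $H$. Since $M$ is $C^2$, the integral of $K(x-\cdot)$ over $\Pi_x\triangle\Sigma$ is locally bounded in $x\in M$. Hence $H_\varepsilon\to H=0$ on $M$, pointwise and locally boundedly. We conclude by letting $\varepsilon\downarrow0$ in \eqref{Qeps}, with dominated convergence on both sides.
\end{proof}

\section{A weighted bound for the nonlocal second fundamental form}

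In this section $v\in\R^3$ is any vector with $|v|\le1$, and $\phi:=1-v\cdot\nu$. The function $\phi$ is $C^1$ on $M$ and homogeneous of degree zero, and $0\le\phi\le2$.

\begin{lem}\label{tilt}
For every $\xi\in C^1_c(M)$,
\begin{equation}\label{tiltineq}
\int_M c^2\phi\,\xi^2\le\iint_{M\times M}\phi(x)^2\big(\xi(x)-\xi(y)\big)^2K(x-y)\,dx\,dy .
\end{equation}
\end{lem}

\begin{proof}
Using Theorem \ref{variation} and expanding the products, we get
\[
0\le Q(\xi\phi,\xi\phi)=Q(\phi,\xi^2\phi)+\iint_{M\times M}\phi(x)\phi(y)\big(\xi(x)-\xi(y)\big)^2K(x-y)\,dx\,dy .
\]
By Lemma \ref{jacobi}, $Q(\phi,\xi^2\phi)=Q(1,\xi^2\phi)=-\int_Mc^2\phi\,\xi^2$. It remains to use $2\phi(x)\phi(y)\le\phi(x)^2+\phi(y)^2$ and the symmetry in $x$ and $y$.
\end{proof}

We now take $\xi$ radial. Let
\[
\beta:=\frac{1-s}{2},\qquad p:=\frac{3+s}{2}=2-\beta,\qquad w=w(\lambda):=2\sinh(\lambda/2),
\]
and define, for $0<r\le2$,
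\[
k(r):=\int_\R\frac{\cosh(\beta\lambda)}{(w^2+r^2)^p}\,d\lambda,\qquad
g(r):=\int_\R\frac{\cosh(\beta\lambda)-1}{(w^2+r^2)^p}\,d\lambda .
\]

\begin{prop}\label{key}
We have
\begin{equation}\label{keyineq}
\iint_{\gamma\times\gamma}\phi(x)\,D(x,y)\,k(|x-y|)\,dx\,dy\le\iint_{\gamma\times\gamma}\phi(x)^2\,g(|x-y|)\,dx\,dy,
\end{equation}
and the left side is finite.
\end{prop}

\begin{proof}
Write points of $M$ as $x=e^a\hat x$ and $y=e^{a+\lambda}\hat y$, with $\hat x,\hat y\in\gamma$ and $a,\lambda\in\R$. If $r=|\hat x-\hat y|$, then $|x-y|^2=e^{2a+\lambda}(w^2+r^2)$, and so
\[
K(x-y)\,dx\,dy=\frac{e^{\beta(2a+\lambda)}}{(w^2+r^2)^p}\,da\,d\lambda\,d\hat x\,d\hat y .
\]
Take $\xi(x)=e^{-\beta a}\eta(a)$, where $\eta\in C_c^\infty(\R)$ and $\|\eta\|_{L^2}=1$. Since $w^2$ is even in $\lambda$, the left side of \eqref{tiltineq}, which is finite, equals twice the left side of \eqref{keyineq}. On the right side of \eqref{tiltineq}, the integral in $a$ is
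\begin{align*}
\int_\R\big(e^{\beta\lambda/2}\eta(a)-e^{-\beta\lambda/2}\eta(a+\lambda)\big)^2da
&=2\big(\cosh(\beta\lambda)-1\big)+\|\eta(\cdot+\lambda)-\eta\|_{L^2}^2\\
&\le2\big(\cosh(\beta\lambda)-1\big)+\lambda^2\|\eta'\|_{L^2}^2\\
&\le2\big(\cosh(\beta\lambda)-1\big)\big(1+\beta^{-2}\|\eta'\|_{L^2}^2\big).
\end{align*}
This proves \eqref{keyineq} with the extra factor $1+\beta^{-2}\|\eta'\|^2_{L^2}$ on the right. The factor tends to $1$ if we replace $\eta$ by $R^{-1/2}\eta(\cdot/R)$ and let $R\to\infty$.
\end{proof}

To compare the two kernels we use the function
\[
\ell(r):=\frac{(2/r)^s-1}{s}=2^s\int_r^2\frac{dt}{t^{1+s}},\qquad 0<r\le2 .
\]
By the concavity of $t\mapsto t^s$,
\begin{equation}\label{ell}
0\le\ell(r)\le\frac2r-1 .
\end{equation}

\begin{lem}\label{kernels}
For $0<r\le2$,
\[
g(r)\le g(2)+2^{-s}\beta^2\,\ell(r)\qquad\text{and}\qquad k(r)\ge g(2)+2^{-s}r^{-2}.
\]
\end{lem}

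\begin{proof}
We substitute $w=ru$. Then $d\lambda=r(1+r^2u^2/4)^{-1/2}du$, so that
\[
r(1+u^2)^{-1/2}\,du\le d\lambda\le r\,du .
\]
Comparing Taylor series, $\cosh(\beta\lambda)-1\le\beta^2(\cosh\lambda-1)=\beta^2w^2/2$. Therefore
\[
0\le-g'(r)=2pr\int_\R\frac{\cosh(\beta\lambda)-1}{(w^2+r^2)^{p+1}}\,d\lambda
\le\frac{\beta^2}{r^{1+s}}\int_\R\frac{p\,u^2\,du}{(1+u^2)^{p+1}} .
\]
After an integration by parts, the last integral equals $\frac12\int_\R(1+u^2)^{-p}du$, which is at most $1$ because $p\ge3/2$. Integrating from $r$ to $2$ gives the first bound, and also $g(r)\ge g(2)$. The second bound follows since $p\le2$:
\[
k(r)-g(r)=\int_\R\frac{d\lambda}{(w^2+r^2)^p}\ge\frac1{r^{2+s}}\int_\R\frac{du}{(1+u^2)^{5/2}}=\frac{4}{3r^{2+s}}\ge\frac{2^{-s}}{r^2}.\qedhere
\]
\end{proof}

\section{An inequality for closed curves of $S^2$}

The next lemma takes the place of an a priori length bound. As in the usual proof of the monotonicity formula, we differentiate a radial multiple of $y-x$ along $\gamma$.

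\begin{lem}\label{curve}
For every $x\in\gamma$,
\[
(1-s)\int_\gamma\ell(|x-y|)\,dy\le L+\int_\gamma D(x,y)\,\ell(|x-y|)\,dy .
\]
\end{lem}

\begin{proof}
Since $\Sigma$ is a cone, $\nu(y)\perp y$. Thus $\tau(y):=y\wedge\nu(y)$ is a unit tangent field on $\gamma$, and $(y,\nu(y),\tau(y))$ is a positive orthonormal frame. For $y\in\gamma\setminus\{x\}$ we abbreviate
\[
r=|y-x|,\quad \omega=\frac{y-x}{r},\quad \ell=\ell(r),\quad D=D(x,y),\quad \delta=1-\tau(x)\cdot\tau(y).
\]

The orthogonal map sending $(x,\nu(x),\tau(x))$ to $(y,\nu(y),-\tau(y))$ has determinant $-1$. Hence $-1$ is one of its eigenvalues, and its trace is at most $1$. That is, $x\cdot y+\nu(x)\cdot\nu(y)-\tau(x)\cdot\tau(y)\le1$, or equivalently $\delta\le D+r^2/2$. By \eqref{ell} we have $r^2\ell\le r(2-r)\le1$, and so
\begin{equation}\label{frames}
\delta\ell\le D\ell+\tfrac12 .
\end{equation}
In addition,
\begin{equation}\label{amgm}
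\big(\omega\cdot\tau(x)\big)\big(\omega\cdot\tau(y)\big)\le\tfrac14|\tau(x)+\tau(y)|^2=1-\tfrac\delta2 .
\end{equation}

Consider now $\Psi(y):=\big(\ell(r)+\frac12\big)\,(y-x)\cdot\tau(x)$. Using $r\ell'(r)=-(1+s\ell)$, then \eqref{amgm}, and finally \eqref{frames}, we see that its derivative along $\tau(y)$ satisfies
\begin{align*}
\partial_\tau\Psi
&=\big(\ell+\tfrac12\big)(1-\delta)-(1+s\ell)\big(\omega\cdot\tau(x)\big)\big(\omega\cdot\tau(y)\big)\\
&\ge(1-s)\ell-\tfrac12-\big(1-\tfrac s2\big)\delta\ell\\
&\ge(1-s)\ell-1-D\ell .
\end{align*}
As $y\to x$ we have $\Psi=O(r^{1-s})$ and $\partial_\tau\Psi=O(r^{-s})$. Hence $\Psi$, extended by $\Psi(x)=0$, is absolutely continuous on each of the closed curves that form $\gamma$. It follows that $\int_\gamma\partial_\tau\Psi\,dy=0$, which gives the lemma.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
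Choose $v:=\frac1L\int_\gamma\nu$ and $\phi:=1-v\cdot\nu$. Then $|v|\le1$, and for every $x\in\gamma$
\begin{equation}\label{choice}
L\,\phi(x)=\int_\gamma D(x,y)\,dy\qquad\text{and}\qquad0\le\phi(x)\le2 .
\end{equation}

Fix $x\in\gamma$, and write again $r=|x-y|$ and $D=D(x,y)$. Since $\beta^2=(1-s)^2/4$, the first bound of Lemma \ref{kernels} and Lemma \ref{curve} give
\[
\int_\gamma g(r)\,dy\le g(2)\,L+2^{-s}\,\frac{1-s}{4}\Big(L+\int_\gamma D\,\ell(r)\,dy\Big).
\]
We multiply by $\phi(x)$ and use \eqref{choice}, to obtain
\[
\phi(x)\int_\gamma g(r)\,dy\le\int_\gamma D\,\Big(g(2)+2^{-s}(1-s)\,\frac{1+2\ell(r)}{4}\Big)\,dy .
\]
By \eqref{ell}, $1+2\ell(r)\le 4/r-1\le4/r^2$. The second bound of Lemma \ref{kernels} therefore yields
\[
\phi(x)\int_\gamma g(r)\,dy\le\int_\gamma D\,k(r)\,dy-s\,2^{-s}\int_\gamma\frac{D}{r^2}\,dy .
\]

We multiply by $\phi(x)$ once more, integrate in $x\in\gamma$, and compare with Proposition~\ref{key}. The terms containing $k$ are finite and cancel, which leaves
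\[
\iint_{\gamma\times\gamma}\frac{\phi(x)\,D(x,y)}{|x-y|^2}\,dx\,dy\le0 .
\]
Thus the continuous nonnegative function $\phi(x)D(x,y)$ vanishes identically. Integrating it in $y$ and using \eqref{choice}, we get $L\phi^2\equiv0$. By \eqref{choice} again, $D\equiv0$.

Hence $\nu$ is a constant vector $\nu_0$. Since $x\cdot\nu(x)=0$, the nonempty union of closed curves $\gamma$ lies in the great circle $S^2\cap\nu_0^\perp$, and so coincides with it. We conclude that $\Sigma=\{x\in\R^3: x\cdot\nu_0<0\}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CCS} X. Cabr\'e, E. Cinti, and J. Serra, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s\sim1$}, J. Reine Angew. Math. 764 (2020), 157--180.

\bibitem{CC} X. Cabr\'e and M. Cozzi, \emph{A gradient estimate for nonlocal minimal graphs}, Duke Math. J. 168 (2019), 775--848.

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, and O. Savin, \emph{Nonlocal minimal surfaces}, Comm. Pure Appl. Math. 63 (2010), 1111--1144.

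\bibitem{CV} L. Caffarelli and E. Valdinoci, \emph{Regularity properties of nonlocal minimal surfaces via limiting arguments}, Adv. Math. 248 (2013), 843--871.

\bibitem{CDSV} H. Chan, S. Dipierro, J. Serra, and E. Valdinoci, \emph{Nonlocal approximation of minimal surfaces: optimal estimates from stability}, arXiv:2308.06328.

\bibitem{CSV} E. Cinti, J. Serra, and E. Valdinoci, \emph{Quantitative flatness results and $BV$-estimates for stable nonlocal minimal surfaces}, J. Differential Geom. 112 (2019), 447--504.

\bibitem{DDPW} J. D\'avila, M. del Pino, and J. Wei, \emph{Nonlocal $s$-minimal surfaces and Lawson cones}, J. Differential Geom. 109 (2018), 111--175.

\bibitem{DSTV} S. Dipierro, J. Serra, R. Tsiamis, and E. Valdinoci, \emph{Stable $s$-minimal hypersurfaces in dimensions seven and eight}, arXiv:2611.17249.

\bibitem{FFMMM} A. Figalli, N. Fusco, F. Maggi, V. Millot, and M. Morini, \emph{Isoperimetry and stability properties of balls with respect to nonlocal energies}, Comm. Math. Phys. 336 (2015), 441--507.

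\bibitem{FV} A. Figalli and E. Valdinoci, \emph{Regularity and Bernstein-type results for nonlocal minimal surfaces}, J. Reine Angew. Math. 729 (2017), 263--273.

\bibitem{FS} R. L. Frank and R. Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008), 3407--3430.

\bibitem{GQWZ} C. Gui, Z. Qian, J. Wei, and M. Zhao, \emph{Stability and exponent transitions for nonlocal Lawson cones}, arXiv:2612.03721.

\bibitem{SV} O. Savin and E. Valdinoci, \emph{Regularity of nonlocal minimal cones in dimension $2$}, Calc. Var. Partial Differential Equations 48 (2013), 33--39.

\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981), 741--797.

\bibitem{T} R. Tsiamis, \emph{Stable $s$-minimal cones in $\R^3$ are flat for $s$ close to zero}, arXiv:2608.21340.

\end{thebibliography}

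\end{document}
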